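# The range of the Jacobian of sphere-valued Sobolev maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which currents are Jacobians of maps in $W^{1,p}(\Omega;\mathbb S^{n-1})$, where $\Omega$ is an $(n+m)$-dimensional domain and $n-1<p<n$. They are the boundaries of integer rectifiable currents that are also boundaries of $L^{p/(n-1)}$ fields. The answer is the same for every space $W^{s,r}$ with $sr=p$. A description was previously available only for circle-valued maps.

We also compute, up to a constant factor, the least energy needed to produce a given singular set. The proof rests on a decomposition of the singular set into dipoles of dyadic sizes.

## 1 Introduction

This paper concerns the inverse problem for the topological singularities of maps $u\in W^{1,p}(\Omega;\mathbb S^{n-1})$, with $\Omega\subset\mathbb R^{n+m}$. These singularities are recorded by the distributional Jacobian $Ju$, an $m$-current which is defined for $p\ge n-1$ and vanishes for $p\ge n$. Which currents occur?

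Alberti, Baldo and Orlandi [ABO03] answered this question for $p=n-1$. For $n-1<p<n$ it was answered by Bousquet [Bou07] when $n=2$. To our knowledge it has remained open for every $n\ge3$, even for maps from the three-dimensional ball to $\mathbb S^2$. Theorem 1.1 settles it for all $n$ and $m$, and also for fractional and higher-order Sobolev spaces.

Our starting point is an idea of Caselli, Freguglia and Picenni [CFP25, Theorem 4.3], introduced to study the limit $p\to n^-$. They split the Jacobian into dipoles, sort the dipoles by length along a geometric sequence of scales, and bound a weighted count of them by the energy. The bound holds because a surface that encloses a nonzero integer charge carries a definite flux, while most surfaces do not see much shorter dipoles.

We show that, with the right weight and a bound on the multiplicities, such a count *characterizes* Jacobians. It can be derived from the flux alone, when no map is given (Theorem 4.3), and it allows one to build a map (Proposition 5.3).

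### 1.1 Main result

Throughout, $n\ge2$ and $m\ge0$ are integers, $\Omega\subset\mathbb R^{n+m}$ is a bounded connected Lipschitz open set, $p\in(n-1,n)$, and
$$N:=n+m,\qquad k:=n-1,\qquad q:=p/k.$$
For $s\in(0,p]$ we put $r:=p/s$ and
$$E_s(u):=\int_\Omega\int_\Omega\frac{|u(x)-u(y)|^r}{|x-y|^{N+p}}\,dx\,dy\quad(s<1),\qquad E_s(u):=\|\nabla u\|^r_{W^{s-1,r}(\Omega)}\quad(s\ge1).$$
Thus $E_1$ is the $p$-energy. We normalize the Jacobian so that a singularity of degree one has multiplicity one. For an $m$-current $\Sigma$ in $\Omega$ we set
$$\mathcal E_s(\Sigma):=\inf\{E_s(u):u\in W^{s,r}(\Omega;\mathbb S^k),\ Ju=\Sigma\},$$
$$\mathbf F_q(\Sigma):=\sup\{\langle\Sigma,\zeta\rangle:\zeta\in\mathcal D^m(\Omega),\ \|d\zeta\|_{L^{q/(q-1)}}\le1\}.$$
We call $\Sigma$ a *rectifiable boundary* if it is the boundary in $\Omega$ of an integer rectifiable current of finite mass. The mass of $\Sigma$ itself may be infinite.

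For $a\in\mathbb R^N$ and an integer $j\ge0$, let $\mathscr G_j(a)$ be the cubical grid with vertex set $a+2^{-j}\mathbb Z^N$. Consider a countable family $(\sigma_i)$ of oriented $(m+1)$-cells of the grids $\mathscr G_j(a)$, with $a$ fixed, and let $\ell_i$ be the side of $\sigma_i$. The family has *multiplicity at most $L$* if no cell occurs more than $L$ times. Its *cost* is $\sum_i\ell_i^{N-p}$. If the cost is finite, then $\sum_i[\![\sigma_i]\!]$ converges in mass. The currents $\partial[\![\sigma_i]\!]$ are called *dipoles*.

**Theorem 1.1.** *Let $s\in(0,p]$, and let $\Sigma$ be an $m$-current in $\Omega$. The following are equivalent.*

1. *(Jacobian) $\Sigma=Ju$ for some $u\in W^{s,p/s}(\Omega;\mathbb S^{n-1})$.*
2. *(Flux) $\Sigma$ is a rectifiable boundary and $\mathbf F_q(\Sigma)<\infty$.*
3. *(Dipoles) $\Sigma=\sum_i\partial[\![\sigma_i]\!]$ in $\Omega$, for a family with bounded multiplicity and finite cost.*

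*Moreover, there is $C=C(n,m,p,s,\Omega)$ such that every rectifiable boundary satisfies*
$$C^{-1}\,\mathbf F_q(\Sigma)^q\le\mathcal E_s(\Sigma)\le C\,\mathbf F_q(\Sigma)^q.\tag{1.1}$$

**Corollary 1.2.** *The range of $J$ on $W^{s,p/s}(\Omega;\mathbb S^{n-1})$ does not depend on $s$. It is the closure, with respect to $\mathbf F_q$, of the boundaries of integer polyhedral currents. Furthermore, for every $\Sigma$ in this range and every $\nu\in\mathbb Z$,*
$$C^{-1}|\nu|^{q}\,\mathcal E_s(\Sigma)\le\mathcal E_s(\nu\Sigma)\le C|\nu|^{q}\,\mathcal E_s(\Sigma),$$
*with $C$ independent of $\nu$ and $\Sigma$.*

**Remark 1.3.** The bound on the multiplicity cannot be dropped. Take cells $\sigma_i$ whose $\ell_i$-neighborhoods are disjoint subsets of $\Omega$, and let $\Sigma=\sum_i\nu_i\partial[\![\sigma_i]\!]$ with $\nu_i\in\mathbb N$. Testing with rescaled copies of one form gives $\mathbf F_q(\Sigma)^q\ge c\,\nu_i^q\ell_i^{N-p}$ for all $i$. Since $q>1$, these numbers can be unbounded while $\sum_i\nu_i\ell_i^{N-p}<\infty$.

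**Remark 1.4.** Our constants degenerate as $p$ tends to $n-1$ or to $n$. We claim nothing about either limit.

### 1.2 Motivation and related works

#### 1.2.1 The critical framework

The Jacobians of maps in $W^{1,n-1}$ are exactly the rectifiable boundaries [ABO03]. Bourgain, Brezis and Mironescu [BBM05] for $m=0$, and Bousquet and Mironescu [BoM14] in general, defined the Jacobian on $W^{s,r}$ for $sr\ge n-1$. The second paper identifies its range when $sr=n-1$, which leaves the interval $n-1<sr<n$.

At the critical exponent a dipole can be squeezed onto the cell it bounds with bounded energy, so different dipoles can be kept out of each other's way. For $p>n-1$, squeezing to thickness $\varepsilon$ costs a factor $\varepsilon^{n-1-p}$. Dipoles then have to overlap, and their interaction is the main difficulty.

#### 1.2.2 The circle-valued framework

For $n=2$ and $s\ge1$, with a sphere as domain, Bousquet [Bou07] showed that the range is the closure of the smooth oriented closed submanifolds of codimension two in $W^{s-2,r}\cap W^{-1,sr}$. We refer to [BM21] for the theory of circle-valued maps, including the factorization that handles $s<1$. In this case a map can be recovered from a $1$-form by integrating and exponentiating. No such formula exists for $n\ge3$.

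For $m=0$, fields in $L^q$ with integer fluxes have also been studied in their own right; see [PR11, CG22] for closure and approximation theorems. These results concern the fields and do not construct sphere-valued maps.

#### 1.2.3 The $p$-energy framework

Polyhedral boundaries can be realized with finite $p$-energy for all $p<n$ [ABO03, Theorem 5.10], and prescribed point singularities were studied in [CH95]. The asymptotics of the energy as $p\to n^-$ are obtained in [CFP25], and in [CLOO25] for more general targets. These two papers do not address the range of $J$ at a fixed exponent.

For $m=0$ and $p$ near $n$, the argument of [CFP25] pairs the closest opposite charges first and bounds $\sum_i\ell_i^{2(n-p)}$ by the energy. The sum with the natural exponent $n-p$ is controlled only up to a logarithm of the number of singularities. We keep their count by scales, but we obtain the dipoles by comparing consecutive grids. This works for every $m$ and gives the natural exponent.

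We borrow several other tools. Averaging over translated grids goes back to Federer and Fleming and was applied to Jacobians in [ABO05]. Deformations at successive scales are summed in [You18]. The rounding of real cochains to bounded integer ones is familiar from quantitative topology [CDMW18]. The model dipole comes from [BCL86, ABO03], and averaging over the singular point of a projection comes from [HL87].

### 1.3 Organization of the paper

Section 2 fixes the notation and states the results we quote. Section 3 shows that Jacobians satisfy the flux condition. Section 4 contains the decomposition into dipoles. In Section 5 we turn dipoles into a map and prove Theorem 1.1 and Corollary 1.2. The proofs of two auxiliary lemmas are postponed to Section 6.

## 2 Definitions and notation

Unless otherwise specified, constants may depend on $n,m,p,s$ and $\Omega$.

### 2.1 Currents and fluxes

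We identify $(N-h)$-currents with $h$-forms having distributional coefficients, through $\langle Z,\zeta\rangle=\int Z\wedge\zeta$. Then $\partial=\pm d$, with a sign that depends only on the dimensions and plays no role. By the Hahn–Banach theorem, if $\mathbf F_q(\Sigma)$ is finite, it is the least $L^q(\Omega)$ norm of a $k$-form $F$ with $dF=\Sigma$.

Given an $h$-form $Z$ and an oriented $h$-cube $\sigma$ parallel to the axes, we write $Z[\sigma]$ for the distribution
$$x\mapsto\int_{x+\sigma}Z.$$
It is defined as the convolution of the relevant coefficient of $Z$ with $\mathcal H^h\llcorner(-\sigma)$. By mollification, $Z[\sigma]$ is additive under subdivision of $\sigma$, and $Z[\partial Q]=(dZ)[Q]$ for every $(h+1)$-cube $Q$.

If $Z\in L^1$, then $Z[\sigma]$ is a function. If $Z$ is an integer rectifiable current of finite mass, carried by a set $M$, then $Z[\sigma]$ is an integer-valued function. Indeed, the area formula for $(y,z)\mapsto y-z$ on $M\times\sigma$ shows that $Z[\sigma](x)$ counts the points of $M\cap(x+\sigma)$ with signed multiplicities.

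### 2.2 Reflection

Since $\Omega$ is Lipschitz, there are an open neighborhood $V$ of $\partial\Omega$ and a bi-Lipschitz involution $\Phi$ of $\overline V$ which fixes $\partial\Omega$ pointwise and exchanges its two sides (see [ABO05, Section 8]). Put $U:=\Omega\cup V$. In Sections 3 and 4 we assume that $U$ contains the $10\sqrt N$-neighborhood of $\Omega$. This is achieved by dilating by a power of two, which only affects the constants.

**Lemma 2.1.** *Let $\Sigma$ be a rectifiable boundary with $\mathbf F_q(\Sigma)<\infty$. There are a $k$-form $F\in L^q(U)$ and an integer rectifiable current $R$ of finite mass such that*
$$dF=dR\ \text{ in }U,\qquad dF=\Sigma\ \text{ in }\Omega,\qquad\|F\|_{L^q(U)}\le C\,\mathbf F_q(\Sigma).$$

*Proof.* Choose such $F$ and $R$ in $\Omega$ and extend them by zero. They are flat chains, and $Z:=F-R$ has boundary supported in $\partial\Omega$. We have $\partial(Z\llcorner V)=\partial Z+Y$, with $Y$ supported in $\Omega\cap\partial V$.

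The push-forward of a flat chain depends only on the values of the map on its support [Fed69, 4.1.15], so $\Phi_\sharp\partial Z=\partial Z$. Hence $Z-\Phi_\sharp(Z\llcorner V)$ has boundary $-\Phi_\sharp Y$, which is supported outside $U$. The currents $F-\Phi_\sharp(F\llcorner V)$ and $R-\Phi_\sharp(R\llcorner V)$ therefore have the required properties. ∎

### 2.3 Sobolev spaces and Jacobians

We use the following case of the Gagliardo–Nirenberg inequality [BM18]. On $\Omega$ or on $\mathbb R^N$, if $|f|\le2$, $0<s_1<s_2\le p$ and $s_2>1$, then
$$\|f\|_{W^{s_1,p/s_1}}^{p/s_1}\le C\,\|f\|_{W^{s_2,p/s_2}}^{p/s_2}.\tag{2.1}$$
For bounded functions, the smallest space in this scale is thus $W^{p,1}$, of smoothness $p$ and integrability $1$. Since $p$ is not an integer and $p<n$, it has the equivalent norm [Tri83, 2.5.7 and 2.5.12]
$$\|f\|_{W^{p,1}(\mathbb R^N)}\simeq\|f\|_{L^1}+\int_{|h|<1/(2n)}\frac{\|\Delta_h^nf\|_{L^1}}{|h|^{N+p}}\,dh,\tag{2.2}$$
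where $\Delta_h^n$ is the $n$-th finite difference.

Let $\omega$ be the volume form of $\mathbb S^k$, normalized to have integral one. For $u\in W^{1,k}(\Omega;\mathbb S^k)$ we set $Ju:=d(u^*\omega)$. This is a rectifiable boundary [ABO03, Theorem 3.8]. By (2.1), the definition applies to $W^{s,r}(\Omega;\mathbb S^k)$ for $s\ge1$.

For $s<1$ we follow [BBM05, BoM14]. Let $u_t$ be the convolution of $u$ with a standard mollifier supported in $B_t$. Let $\tilde\omega$ be a smooth $k$-form on $\mathbb R^n$ which, outside a compact subset of $B_{1/2}$, equals the pull-back of $\omega$ by $y\mapsto y/|y|$. Then
$$Ju:=\lim_{t\to0^+}d(u_t^*\tilde\omega).\tag{2.3}$$
In the next section we check that the limit exists and does not depend on $\tilde\omega$. For $u\in W^{1,k}$ we have $u_t^*\tilde\omega\to u^*\omega$ in $L^1_{\rm loc}$, so the two definitions agree.

## 3 The flux estimate for Jacobians

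This section gives the easier inequality in (1.1). For $s<1$ the argument adapts the extension method of [BBM05].

**Proposition 3.1.** *If $u\in W^{s,r}(\Omega;\mathbb S^k)$, then $Ju$ is a rectifiable boundary and $\mathbf F_q(Ju)^q\le CE_s(u)$.*

*Proof.* Let $s\ge1$. We have $|u^*\omega|^q\le C|\nabla u|^p$, which settles $s=1$. For $s>1$, apply (2.1) and the Poincaré inequality to $u$ minus its mean to get $E_1(u)\le CE_s(u)$.

Let now $s<1$. Extend $u$ to $U$ by $u\circ\Phi$, which multiplies its energy by at most a constant. On $\Omega\times(0,1]$ put $\mathbf u(x,t):=u_t(x)$, so that $|D\mathbf u|\le C/t$. Define
$$\tau(x):=\inf\{t\in(0,1]:|u_t(x)|\le1/2\},\qquad\inf\varnothing:=\infty.$$
If $|u_t(x)|\le1/2$ and $|u(x)|=1$, then
$$2^{-r}\le|u_t(x)-u(x)|^r\le Ct^{p}\int_U\frac{|u(x)-u(y)|^r}{|x-y|^{N+p}}\,dy.$$
Therefore
$$\int_\Omega\tau^{-p}\,dx\le CE_s(u).\tag{3.1}$$

Write $\mathbf u^*d\tilde\omega=T_t+dt\wedge G_t$, where $T_t=d(u_t^*\tilde\omega)$. This form is closed, so $\partial_tT_t=dG_t$. Moreover $|G_t|\le Ct^{-n}\mathbf 1_{\{\tau\le t\}}$. Hence $G:=\int_0^1G_t\,dt$ converges absolutely and $|G|\le C\tau^{-k}$. The limit (2.3) thus exists, and
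$$Ju=T_1-dG,\qquad\|G\|_{L^q}^q\le CE_s(u).\tag{3.2}$$

If $T_1=0$, the estimate is proved. Otherwise $|u_1(x)|\le1/2$ at some $x\in\Omega$. Then $|u-u_1(x)|\ge1/2$ almost everywhere on $B_1(x)$, which forces $E_s(u)\ge c$. Since $T_1$ is the differential of a form bounded by $C$, the estimate holds in this case too.

Two choices of $\tilde\omega$ differ by a form $\alpha$ supported in $B_{1/2}$, and $|u_t^*\alpha|\le C\tau^{-k}\mathbf 1_{\{\tau\le t\}}\to0$ in $L^1$. So $Ju$ does not depend on the choice. Note that $d\tilde\omega=\eta\,dy$ with $\eta\in C_c^\infty(B_{1/2})$ and $\int\eta=1$. By the compactly supported Poincaré lemma, every such $\eta$ occurs.

It remains to prove integrality. Let $M_y:=\mathbf u^{-1}(y)$, and let $P(x,t):=x$. By the coarea formula,
$$\int_{B_{1/2}}\mathcal H^{m+1}(M_y)\,dy\le C\int_\Omega\tau^{-k}\,dx<\infty.$$
With suitable orientations of the level sets, the same formula turns (3.2) into
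$$Ju=\int\eta(y)\,\Sigma_y\,dy,\qquad\Sigma_y:=[\![u_1^{-1}(y)]\!]-dP_\sharp[\![M_y]\!].$$
Since $\eta$ is arbitrary, testing with a countable $C^1$-dense family of forms gives $Ju=\Sigma_y$ for almost every $y\in B_{1/2}$. Finally, for almost every $y$ the current $[\![u_1^{-1}(y)]\!]$ is the Jacobian of $(u_1-y)/|u_1-y|\in W^{1,k}(\Omega;\mathbb S^k)$. Both terms of $\Sigma_y$ are therefore rectifiable boundaries. ∎

## 4 The decomposition into dipoles

We need two preliminary lemmas. The first compares consecutive grids.

Let $K^0$ be the union of the closed unit cubes of $\mathscr G_0(0)$ that meet the $4\sqrt N$-neighborhood of $\Omega$. For $a\in[0,1]^N$, the set $K:=a+K^0$ is a compact subset of $U$ and contains the $3\sqrt N$-neighborhood of $\Omega$.

An $h$-cell of $\mathscr G_j(a)$ has the form $\sigma=z+2^{-j}[0,1]^I$, where $I$ is a set of $h$ coordinate directions. We orient it by $dx_I$ and associate with it the $(N-h)$-cell $\sigma^*:=z+2^{-j}[-1,0]^{I^c}$ of the same grid.

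Let $C_j^h$ be the space of real cochains on the $h$-cells of $\mathscr G_j(a)$ contained in $K$, and let $\delta$ be the coboundary. Let $\pi:C_{j+1}^h\to C_j^h$ be summation over subcells. A cochain $c\in C^h_j$ defines the current
$$\mathsf D_jc:=\sum_\sigma c(\sigma)\,(\mathcal H^{N-h}\llcorner\sigma^*)\,dx_I=\sum_\sigma\pm c(\sigma)[\![\sigma^*]\!].$$

**Lemma 4.1.** *There are linear maps $\iota:C_j^h\to C_{j+1}^h$ and $H:C_{j+1}^h\to C_{j+1}^{h-1}$ with the following properties.*

* *(a) Their matrices have integer entries, and every row and column has $\ell^1$ norm at most $C(N)$. The map $\iota$ does not increase the supremum norm.*
* *(b) The maps $\pi$ and $\iota$ commute with $\delta$, and*
$$\pi\iota=1,\qquad\pi H=0,\qquad1-\iota\pi=\delta H+H\delta.$$
* *(c) In $\Omega$ we have $d\mathsf D_j=\mathsf D_j\delta$ and $\mathsf D_{j+1}\iota=\mathsf D_j$.*

The proof is in the Appendix. The second lemma is the weighted count. Given a $k$-form $F\in L^q(U)$, define $f_j\in C_j^k$, for almost every $a$, by $f_j(\sigma):=\int_\sigma F$. Call $\sigma$ *active* if $|f_j(\sigma)|\ge\varepsilon_0:=1/(2n+1)$, and set
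$$e_j=e_j(a):=\sum_{\sigma\text{ active}}|f_j(\sigma)|.$$
There are at most $e_j/\varepsilon_0$ active cells at level $j$.

**Lemma 4.2.** *We have*
$$\int_{[0,1]^N}\sum_{j\ge0}2^{-j(N-p)}e_j(a)\,da\le C\int_U|F|^q\,dx.\tag{4.1}$$
*Moreover, $\langle\mathsf D_jf_j,\zeta\rangle\to\langle F,\zeta\rangle$ in $L^1(da)$ for every $\zeta\in\mathcal D^{m+1}(\Omega)$.*

*Proof.* By Fubini's theorem, every measurable $\varphi\ge0$ satisfies
$$\int_{[0,1]^N}\sum_\sigma\int_\sigma\varphi\,d\mathcal H^k\,da\le\binom Nk2^{j(N-k)}\int_U\varphi\,dx,\tag{4.2}$$
where the sum is over the $k$-cells of level $j$ in $K$.

Let $\varphi_j:=|F|\mathbf 1_{\{|F|>\varepsilon_02^{jk}/2\}}$. Then $|f_j(\sigma)|\le\varepsilon_0/2+\int_\sigma\varphi_j$, so $|f_j(\sigma)|\le2\int_\sigma\varphi_j$ on active cells. By (4.2), the left-hand side of (4.1) is at most
$$C\int_U|F|\sum_{j:\,2^{jk}<2|F|/\varepsilon_0}2^{j(p-k)}\,dx\le C\int_U|F|^{1+(p-k)/k}\,dx.$$
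Here we used $p>k$. The last exponent equals $q$.

If $F$ is uniformly continuous, then $\langle\mathsf D_jf_j,\zeta\rangle$ is a Riemann sum up to a vanishing error, and it converges to $\langle F,\zeta\rangle$ uniformly in $a$. In general, (4.2) bounds its $L^1(da)$ norm by $C\|\zeta\|_\infty\|F\|_{L^1}$. The second claim follows by density. ∎

We now come to the central step of the paper.

**Theorem 4.3.** *There is $L_0=L_0(n,m,\Omega)$ with the following property. Every rectifiable boundary $\Sigma$ with $\mathbf F_q(\Sigma)<\infty$ can be written in $\Omega$ as $\sum_i\partial[\![\sigma_i]\!]$, where the family has multiplicity at most $L_0$ and*
$$\sum_i\ell_i^{N-p}\le C\,\mathbf F_q(\Sigma)^q.$$

*Proof.* In this proof, *bounded* means bounded in the supremum norm by a constant that depends only on $n$, $m$ and $\Omega$.

*Step 1: choice of the grid.* Take $F$ and $R$ from Lemma 2.1. Let $f_j$ be as above, and define $g_j\in C_j^k$ by $g_j(a+\sigma):=R[\sigma](a)$. By Section 2.1, for almost every $a$ and all $j$, the cochain $g_j$ is integer-valued and
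$$\delta f_j=\delta g_j,\qquad\pi f_{j+1}=f_j,\qquad\pi g_{j+1}=g_j.$$
By Lemma 4.2 and a diagonal argument, we can fix such an $a$ for which
$$\sum_j2^{-j(N-p)}e_j\le C\,\mathbf F_q(\Sigma)^q\tag{4.3}$$
and, along a subsequence of $j$,
$$\langle d\mathsf D_jf_j,\zeta\rangle\to\langle\Sigma,\zeta\rangle\tag{4.4}$$
for all $\zeta$ in a countable $C^1$-dense subset of $\mathcal D^m(\Omega)$.

An $n$-cell has $2n$ faces, and $\delta f_j$ is integer-valued. Hence
$$\delta f_j(Q)=0\quad\text{if no face of the $n$-cell }Q\text{ is active}.\tag{4.5}$$

*Step 2: rounding at all scales.* We construct integer cochains $w_j\in C_j^k$ and bounded integer cochains $\beta_j\in C_j^{k-1}$ such that
$$w_j-f_j\text{ is bounded},\qquad\delta w_j=\delta f_j,\qquad\pi w_{j+1}-w_j=\delta\beta_j.\tag{4.6}$$

The cochains $z_j:=f_j-g_j$ are cocycles with $\pi z_{j+1}=z_j$. Lemma 4.1(b) gives $z_{j+1}=\iota z_j+\delta Hz_{j+1}$. Define $\psi_0:=0$ and $\psi_{j+1}:=\iota\psi_j+Hz_{j+1}$. Then
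$$z_j=\iota^jz_0+\delta\psi_j,\qquad\pi\psi_{j+1}=\psi_j.$$

The cocycles in $C_0^k$ form the kernel of a finite integer matrix that does not depend on $a$. This kernel has a basis of integer vectors. Rounding the coordinates in that basis, we write $z_0=z'+z''$, where $z'$ is an integer cocycle and $z''$ is a bounded cocycle.

Let $\phi_j:=\psi_j-\lfloor\psi_j\rfloor$, with integer parts taken cell by cell, and set
$$w_j:=f_j-\iota^jz''-\delta\phi_j=g_j+\iota^jz'+\delta\lfloor\psi_j\rfloor,$$
$$\beta_j:=\phi_j-\pi\phi_{j+1}=\pi\lfloor\psi_{j+1}\rfloor-\lfloor\psi_j\rfloor.$$
The last expression in each line shows integrality. The middle expressions give (4.6) and the boundedness of $\beta_j$.

*Step 3: the dipoles.* The cochain $w_j$ may be large on active cells. We discard these values and leave the corresponding flux to be realized at finer scales:
$$W_j(\sigma):=\begin{cases}0&\text{if }\sigma\text{ is active},\\ w_j(\sigma)&\text{otherwise}.\end{cases}$$
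By (4.6), $W_j$ is a bounded integer cochain. By (4.5), $\delta W_j$ is nonzero on at most $Ce_j$ cells. For $j\ge0$ define
$$S_{j+1}:=H\delta W_{j+1}+\iota\big(\pi W_{j+1}-W_j-\delta\beta_j\big)\in C_{j+1}^k.$$
This is a bounded integer cochain. By (4.6), the expression in parentheses equals
$$\pi(W_{j+1}-w_{j+1})-(W_j-w_j),$$
which involves only active cells. Lemma 4.1(a) then shows that $S_{j+1}$ is nonzero on at most $C(e_j+e_{j+1})$ cells. Since $\delta H\delta W_{j+1}=(1-\iota\pi)\delta W_{j+1}$, we also have
$$\delta S_{j+1}=\delta W_{j+1}-\iota\,\delta W_j.\tag{4.7}$$

At the top level, put $S_0:=W_0$ if some cell of level $0$ is active, and $S_0:=0$ otherwise. In both cases $\delta S_0=\delta W_0$, by (4.5). The number of cells of level $0$ depends only on $\Omega$, so $S_0$ is nonzero on at most $Ce_0$ cells.

Write each current $\mathsf D_jS_j$ as a sum of oriented $(m+1)$-cells of $\mathscr G_j(a)$, repeated according to their multiplicities. The resulting family has bounded multiplicity. By (4.3), its cost is at most $C\,\mathbf F_q(\Sigma)^q$.

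*Step 4: identification of the sum.* By (4.6), (4.7) and Lemma 4.1(c), in $\Omega$ we have
$$d\sum_{i=0}^j\mathsf D_iS_i=d\mathsf D_jW_j=d\mathsf D_jf_j+d\mathsf D_j(W_j-w_j).$$
On active cells $|w_j|\le C|f_j|$. Hence $\mathsf D_j(W_j-w_j)$ has mass at most $C2^{-j(N-k)}e_j$, which tends to zero by (4.3). The series $\sum_i\mathsf D_iS_i$ converges in mass, so (4.4) gives $d\sum_i\mathsf D_iS_i=\Sigma$. Reversing all orientations if necessary, we obtain the theorem. ∎

## 5 Proof of the main result

### 5.1 From dipoles to maps

We identify $\mathbb S^k$ with $\mathbb R^k\cup\{\infty\}$ and denote by $e$ the point corresponding to $0$. We first recall the model dipole.

**Lemma 5.1.** *Let $\sigma\subset\mathbb R^{m+1}\times\{0\}\subset\mathbb R^{m+1}\times\mathbb R^k$ be an oriented compact convex polytope of dimension $m+1$. There is $v\in W^{1,p}_{\rm loc}(\mathbb R^N;\mathbb S^k)$, smooth outside $\partial\sigma$, such that*
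$$Jv=\partial[\![\sigma]\!],\qquad|D^lv|\le C(N)\operatorname{dist}(\cdot,\partial\sigma)^{-l}\quad(1\le l\le n),$$
*and $v=e$ outside $\{(x',x''):x'\in\sigma,\ |x''|\le\operatorname{dist}(x',\partial\sigma)\}$.*

*Proof.* Let $\varrho$ be a regularized distance in the interior of $\sigma$ [Ste70, Chapter VI]. It is smooth, with $c\operatorname{dist}(\cdot,\partial\sigma)\le\varrho\le\operatorname{dist}(\cdot,\partial\sigma)$ and $|D^l\varrho|\le C\varrho^{1-l}$. Let $\varphi:\mathbb R^k\to\mathbb S^k$ be smooth, of degree $\pm1$, and equal to $e$ outside the unit ball.

Put $v(x',x''):=\varphi(x''/\varrho(x'))$ over the interior of $\sigma$, and $v:=e$ elsewhere. The derivative bounds follow from the chain rule. They give $v\in W^{1,p}_{\rm loc}$, because $\partial\sigma$ has codimension $n>p$.

By the coarea formula, $v^*\omega$ is the integral, with respect to $\varphi^*\omega(\xi)$, of the currents carried by the graphs $\{x''=\xi\varrho(x')\}$. All these graphs have the same boundary as $\sigma$. A suitable choice of the sign of $\deg\varphi$ gives $Jv=\partial[\![\sigma]\!]$. ∎

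To superpose dipoles we need a multiplication on the sphere. The next lemma, proved in the Appendix, provides one that is singular at a single movable point. Let $X:=\mathbb S^k\times\mathbb S^k$.

**Lemma 5.2.** *Let $n\ge3$. There are a coordinate ball $B\subset(\mathbb S^k\setminus\{e\})^2$ and smooth maps $\mu_b:X\setminus\{b\}\to\mathbb S^k$, depending smoothly on $b\in B$, such that:*

* *(a) $\mu_b(y,e)=\mu_b(e,y)=y$ for all $y\in\mathbb S^k$;*
* *(b) $|D^l\mu_b|\le C(n)\operatorname{dist}(\cdot,b)^{-l}$ for $1\le l\le n$;*
* *(c) $\deg\mu_b(f,f')=\deg f+\deg f'$ for every continuous $(f,f'):\mathbb S^k\to X\setminus\{b\}$.*

For $n=2$ we use instead the group law of $\mathbb S^1$, with neutral element $e$. Everything below then holds with no parameter $b$ and no singular point.

Given $x\in\mathbb R^N$ and $t>0$, we say that $\lambda\ge0$ *controls* a map $v$ at $(x,t)$ if $v$ is smooth on the ball of center $x$ and radius $\min\{t,1/\lambda\}$, and $|D^lv|\le\lambda^l$ there for $1\le l\le n$. Any larger number then also controls $v$.

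Suppose that $\lambda$ and $\lambda'$ control $v$ and $v'$ at $(x,t)$, and let $\xi_b:=\operatorname{dist}((v(x),v'(x)),b)$. For a large constant $C$, the number
$$\lambda_b:=C(\lambda+\lambda')/\xi_b$$
controls $\mu_b(v,v')$ at $(x,t)$. Indeed, on the corresponding ball the map $(v,v')$ stays at distance at least $\xi_b/2$ from $b$, so (b) and the chain rule apply.

Now let $b$ be uniformly distributed in $B$. Since $n<2k=\dim X$ for $n\ge3$, the mean of $\xi_b^{-n}$ is bounded by a constant. Thus
$$(\mathbb E\lambda_b^n)^{1/n}\le C_0(\lambda+\lambda'),\qquad C_0=C_0(n,m)\ge1.\tag{5.1}$$
If $v'=e$ on $B_t(x)$, then by (a) the number $\lambda$ itself controls $\mu_b(v,v')$, and no constant is lost.

**Proposition 5.3.** *Let $(\sigma_i)$ be a family with multiplicity at most $L$ and finite cost. There is $u:\mathbb R^N\to\mathbb S^k$ such that*
$$Ju=\sum_i\partial[\![\sigma_i]\!],\qquad\|u-e\|_{W^{p,1}(\mathbb R^N)}\le C(n,m,p,L)\sum_i\ell_i^{N-p}.\tag{5.2}$$

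*Proof.* In Steps 1–4 we assume that the family is finite. Let $v_i$ be the map given by Lemma 5.1 for $\sigma_i$, and set
$$O_i:=\{\operatorname{dist}(\cdot,\sigma_i)<2\ell_i\},\qquad\varrho_i:=\operatorname{dist}(\cdot,\partial\sigma_i).$$
The number $C/\varrho_i(x)$ controls $v_i$ at $(x,t)$ for every $t$. If $x\notin O_i$ and $t\le\ell_i$, then $v_i=e$ on $B_t(x)$.

*Step 1: a random product.* Fix $\varepsilon\in(0,1)$ with $p/(1-\varepsilon)<n$, and an integer $\kappa$ with $2^{\kappa\varepsilon}\ge2C_0$. Each $O_i$ meets at most $C(N)L$ of the sets $O_{i'}$ with $\ell_{i'}=\ell_i$. We can therefore split the indices into at most $C(N)L\kappa$ classes so that, within each class:

* cells with equal sides have disjoint sets $O_i$;
* unequal sides differ by a factor of at least $2^\kappa$.

In each class, start from the constant map $e$ and run through the indices in order of nonincreasing $\ell_i$. At index $i$, replace the current map $v$ by $\mu_{b_i}(v,v_i)$. Then multiply the maps obtained from the different classes, one after another, in the same way. Every multiplication uses a new independent parameter, uniform in $B$. Call the result $u$.

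For $t=2^{-j}$, let $u^t$ be obtained with the same parameters after replacing $v_i$ by $e$ whenever $\ell_i<t$. Then $u=u^t$ almost everywhere outside
$$Z_t:=\bigcup_{\ell_i<t}O_i.$$

By Sard's theorem, almost surely each parameter is a regular value of the pair of maps to which it is applied. Its preimage has codimension $2k\ge n$. Hence all the maps involved are smooth outside a closed set $\Gamma$ which is a countable union of submanifolds of dimension at most $m$.

*Step 2: a pointwise estimate.* Define
$$\Theta(x):=\max_{i:\,x\in O_i}\frac1{\ell_i}\Big(\frac{\ell_i}{\varrho_i(x)}\Big)^{1/(1-\varepsilon)},$$
with $\Theta(x):=0$ if there is no such $i$. Since $\partial\sigma_i$ has codimension $n>p/(1-\varepsilon)$,
$$\int_{\mathbb R^N}\Theta^p\,dx\le C\sum_i\ell_i^{N-p}.\tag{5.3}$$

Fix $t=2^{-j}$ and $x\notin\bigcup_i\partial\sigma_i$. We claim that $u^t$ is controlled at $(x,t)$ by a random number $\lambda$ with
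$$(\mathbb E\lambda^n)^{1/n}\le C\,\Theta(x).\tag{5.4}$$

Consider one class. Only its indices with $x\in O_i$ and $\ell_i\ge t$ affect the map on $B_t(x)$. List them as $i_1,i_2,\dots$, from the smallest cell to the largest. By (5.1), independence and Minkowski's inequality, the map of this class is controlled by a random number whose $L^n$ norm is at most
$$C\sum_\alpha\frac{C_0^\alpha}{\varrho_{i_\alpha}(x)}\le C\max_\alpha\frac{(2C_0)^{\alpha-1}}{\varrho_{i_\alpha}(x)}\le C\max_\alpha\ell_{i_1}^{-\varepsilon}\,\frac{\ell_{i_\alpha}^{\varepsilon}}{\varrho_{i_\alpha}(x)}.$$
The last inequality uses $\ell_{i_\alpha}/\ell_{i_1}\ge2^{\kappa(\alpha-1)}$.

By definition, $\ell_{i_\alpha}^\varepsilon/\varrho_{i_\alpha}(x)\le\Theta(x)^{1-\varepsilon}$. Also $\ell_{i_1}^{-1}\le C\Theta(x)$, because $\varrho_i\le C\ell_i$ on $O_i$. The bound for one class is therefore $C\Theta(x)$. Combining the classes requires a bounded number of further applications of (5.1), and (5.4) follows.

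*Step 3: the norm.* Let $t=2^{-j}$ and $t/2\le2n|h|<t$. If $\lambda$ controls $u^t$ at $(x,t)$ and $\lambda t\le1$, then $|\Delta_h^nu^t(x)|\le(\lambda t)^n$. In any case $|\Delta_h^nu^t|\le2^n$. Hence (5.4) gives
$$\mathbb E\|\Delta_h^nu\|_{L^1}\le C|Z_t|+C\int_{\mathbb R^N}\min\{1,t\Theta\}^n\,dx.$$
Integrating against $|h|^{-N-p}\,dh$, we find that the mean of the integral in (2.2) is at most
$$C\sum_{j\ge0}2^{jp}\sum_{\ell_i<2^{-j}}\ell_i^N+C\int_{\mathbb R^N}\sum_{j\ge0}2^{jp}\min\{1,2^{-j}\Theta\}^n\,dx.$$
The first term is at most $C\sum_i\ell_i^{N-p}$. Since $0<p<n$, the second is at most $C\int\Theta^p$, which is bounded by (5.3).

Finally, $u=e$ outside $\bigcup_iO_i$, so $\|u-e\|_{L^1}\le C\sum_i\ell_i^N\le C\sum_i\ell_i^{N-p}$. We fix parameters for which the estimate in (5.2) and the conclusion of Step 1 hold. By (2.1), $u-e\in W^{1,p}(\mathbb R^N)$.

*Step 4: the Jacobian.* Let $Q$ be an $n$-cube parallel to the axes. Since $m+k<N$, the set $x+\partial Q$ misses $\Gamma$ for almost every $x$. For such $x$, Lemma 5.2(c) shows that the degree of $u$ on $x+\partial Q$ is the sum of the degrees of the $v_i$. In other words,
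$$\Big(Ju-\sum_iJv_i\Big)[Q]=\Big(u^*\omega-\sum_iv_i^*\omega\Big)[\partial Q]=0.$$
Divide by the volume of $Q$ and shrink $Q$ to the origin. This shows that every coefficient of $Ju-\sum_iJv_i$ vanishes, which proves (5.2) for finite families.

*Step 5: infinite families.* Apply the result to an exhaustion by finite subfamilies. By (2.1), a subsequence of the resulting maps converges almost everywhere and weakly in $W^{1,p}_{\rm loc}$ to a sphere-valued map $u$. The estimate passes to the limit by (2.2) and Fatou's lemma.

Since $p>k$, the minors of order $k$ of the gradients converge weakly in $L^q_{\rm loc}$. The maps converge boundedly almost everywhere, so the pull-backs of $\omega$ converge to $u^*\omega$ as distributions. Thus the identity in (5.2) also passes to the limit. ∎

### 5.2 Conclusion

*Proof of Theorem 1.1.* Proposition 3.1 shows that (1) implies (2), and it gives the first inequality in (1.1). Theorem 4.3 shows that (2) implies (3).

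Assume (3), and let $u$ be the restriction to $\Omega$ of the map given by Proposition 5.3. Then $Ju=\Sigma$. By (2.1), $u\in W^{s,p/s}(\Omega;\mathbb S^k)$ and
$$E_s(u)\le C\|u-e\|_{W^{p,1}(\mathbb R^N)}\le C\sum_i\ell_i^{N-p},$$
where the last constant also depends on the multiplicity. This proves (1). Applying the same estimate to the family of Theorem 4.3, whose multiplicity is at most $L_0$, gives the second inequality in (1.1). ∎

*Proof of Corollary 1.2.* Condition (2) does not involve $s$. The estimate for $\nu\Sigma$ follows from (1.1) and the homogeneity of $\mathbf F_q$.

Let $\Sigma$ belong to the range, and write it as in (3). Propositions 5.3 and 3.1, applied to the tails of the series, give
$$\mathbf F_q\Big(\Sigma-\sum_{i\le M}\partial[\![\sigma_i]\!]\Big)^q\le C\sum_{i>M}\ell_i^{N-p}\longrightarrow0\qquad\text{as }M\to\infty.$$
So $\Sigma$ lies in the closure of the integer polyhedral boundaries.

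Conversely, integer polyhedral boundaries satisfy (2), by Lemma 5.1 and the additivity of that condition. Suppose that a sequence of them converges to $\Sigma$ in $\mathbf F_q$. By (1.1), they are the Jacobians of a bounded sequence in $W^{1,p}(\Omega;\mathbb S^k)$. As in Step 5 above, a weak limit of a subsequence has Jacobian $\Sigma$. ∎

## 6 Appendix

*Proof of Lemma 4.1.* Consider first the real line. Let $[z,z+\ell]$ be a coarse edge, with midpoint $\bar z$, left half $A$ and right half $A'$. For a coarse $0$-cochain $\phi$ and a coarse $1$-cochain $f$, put
$$\iota\phi(z):=\phi(z),\qquad\iota\phi(\bar z):=\phi(z+\ell),\qquad\iota f(A):=f([z,z+\ell]),\qquad\iota f(A'):=0.$$
For a fine $1$-cochain $f$, put $Hf(z):=0$ and $Hf(\bar z):=-f(A')$. Let $H$ vanish on $0$-cochains.

The identities in (b) follow by substitution. So do those in (c), since at level $\ell$ the current $\mathsf D\phi$ is the step function $\sum_z\phi(z)\mathbf 1_{[z-\ell,z]}$, while $\mathsf Df$ has an atom of size $f([z,z+\ell])$ at each $z$.

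The grid in $\mathbb R^N$ is a product of one-dimensional grids, and $\pi$ and $\mathsf D_j$ are the tensor products of their one-dimensional versions. Marking one-dimensional operators by the subscript $1$, define
$$\iota:=\iota_1^{\otimes N},\qquad H:=\sum_{i=1}^N(\iota_1\pi_1)^{\otimes(i-1)}\otimes H_1\otimes1^{\otimes(N-i)},$$
with the usual sign rule for graded tensor products. Then $\delta H+H\delta$ telescopes to $1-\iota\pi$. Every term of $\pi H$ contains the factor $\pi_1H_1=0$. The other identities, and (a), follow factor by factor.

Finally, the value of $\iota c$ or $Hc$ on a cell depends only on the values of $c$ inside the smallest closed coarse cell containing it. So the operators restrict to $K$ and still satisfy (a) and (b). Property (c) holds in $\Omega$ because every cell $\sigma$ for which $\sigma^*$ meets $\Omega$ lies in $K$. ∎

*Proof of Lemma 5.2.* Let $X_0:=(\mathbb S^k\times\{e\})\cup(\{e\}\times\mathbb S^k)$. The complement of $X_0$ is a copy of $\mathbb R^{2k}$, with coordinate $\xi=(y/|y|^2,z/|z|^2)$. The point $\xi=0$ is $o:=(\infty,\infty)$.

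Choose a smooth function $\vartheta:X\setminus\{o\}\to(0,\infty)$ equal to $1$ near $X_0$ and to $|\xi|$ near $o$. Define
$$\mu(y,z):=\vartheta(y,z)\,(y+z)\in\mathbb R^k\cup\{\infty\}.$$
At every point of $X\setminus\{o\}$, at least one of $y$ and $z$ is finite. Translations and dilations of $\mathbb R^k$ act smoothly on $\mathbb S^k$, so $\mu$ is smooth on $X\setminus\{o\}$. It satisfies (a). Near $o$ it is homogeneous of degree zero in $\xi$, which gives (b) with $o$ in place of $b$.

Let $\chi\in C_c^\infty(\mathbb R^{2k})$ equal $1$ near $0$. For $b$ in a small ball $B$ around $0$, the map $\Psi_b(\xi):=\xi-\chi(\xi)b$ extends to a diffeomorphism of $X$. It is the identity near $X_0$ and sends $b$ to $o$. Its derivatives, and those of its inverse, are bounded uniformly in $b$. Hence $\mu_b:=\mu\circ\Psi_b$ satisfies (a) and (b).

The space $X\setminus\{b\}$ deformation retracts onto $X_0$. By (a), the cohomology class $\mu_b^*[\omega]$ agrees on $X_0$ with the sum of the pull-backs of $[\omega]$ under the two projections. The two classes therefore agree on $X\setminus\{b\}$, which proves (c). ∎
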